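# Convergence of quantum cohomology and the Stokes structure of projective bundles and blowups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the big quantum cohomology of every smooth projective variety converges. We then show that the formal decompositions of the quantum connection of a projective bundle and of a blowup are Borel summable, and that their sums induce Orlov's decomposition up to explicit mutations. As applications, Gamma conjecture II holds for $\overline M_{0,n}$, for complete flag varieties of types A and C, and for all Fano threefolds with semisimple quantum cohomology.

## 1. Introduction

### Notation

Varieties are smooth, connected and projective over $\mathbb C$. The parameter $\tau$ is even, but $\star=\star_\tau$ acts on all of $H^*(X)=H^*(X,\mathbb C)$. The quantum connection is
$$\nabla_\alpha=\partial_\alpha+z^{-1}\alpha\star,\qquad \nabla_{z\partial_z}=z\partial_z-z^{-1}\mathsf E\star+\mu,$$
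where $\mathsf E$ is the Euler field and $\mu=(\deg-\dim X)/2$. Let $M_X$ be the standard fundamental solution. It satisfies $z\partial_\alpha M_X=M_X\circ(\alpha\star)$ and equals $e^{\tau/z}$ modulo Novikov variables.

Put $K(X)=(K^0_{\rm top}\oplus K^1_{\rm top})/\text{torsion}$. The Gamma integral structure [I3, §1] assigns to $E\in K(X)$ the flat section
$$s_E=M_X^{-1}z^{-\mu}z^{c_1(X)}\gamma(E),\qquad \gamma(E)=(2\pi)^{-\dim X/2}\,\widehat\Gamma_X\,(2\pi\mathrm i)^{\deg/2}\operatorname{ch}E .$$
The nondegenerate pairing $[E,F)=(s_E(e^{-\pi\mathrm i}z),s_F(z))$ is the Euler form, up to a nonzero constant on $K^1_{\rm top}$.

Suppose $\mathsf E\star$ has simple eigenvalues $v_a$ with $\operatorname{Im}(e^{-\mathrm i\theta}v_a)$ strictly decreasing. The *asymptotic basis* consists of the flat sections $y_a$ such that $e^{v_a/z}y_a$ tends to an eigenvector of Poincaré square $1$ as $z\to0$ in $|\arg z-\theta|<\pi/2+\varepsilon$. It is unique up to signs. We consider two properties, both of which include generic semisimplicity.

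- **(II)** $y_a=s_{E_a}$ for a full exceptional collection $(E_a)$.
- **(II$_K$)** $y_a=s_{E_a}$ for a $\mathbb Z$-basis $(E_a)$ of $K(X)$.

Property (II) is Gamma conjecture II, the refinement of Dubrovin's conjecture in [GGI]. Changing $(\tau,\theta)$ mutates the basis, so neither property depends on $(\tau,\theta)$ [GGI, §4].

### Previous results

*Convergence* was conjectured in [KM, §4.3] and [CK, Conjecture 8.1.2]. Known cases include toric varieties [I1], hyperplane insertions on complete intersections [Z], flag varieties [LLYZ] and GKM manifolds [Mi]; see also [I6]. McLean [Mc] obtained the first bound valid for all $X$, by comparison with projective space. As he notes, it does not give convergence.

*Stokes structures.* Iritani–Koto [IK] and Iritani [I4] decomposed the quantum connection of a projective bundle and of a blowup formally. They predicted that the decomposition is analytic in the parameters, lifts to sectors, and matches Orlov's decomposition through the Gamma structure ([IK, Remark 1.11], [I4, §1.1]). This was known for weak Fano toric blowups [I2]. Shen–Shoemaker [SS] proved a version that counts only contracted curves. Milanov–Xia [MX] identified the exceptional objects of a point blowup, assuming convergence and semisimplicity.

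*Gamma conjecture II* was known for Grassmannians [GGI], toric Fano manifolds [FZ], quadrics [HK], del Pezzo surfaces [HKLS1], Milnor hypersurfaces [HKLS2] and the quadric projective bundle of [Li]. The general projective bundle problem is described as open in [HKLS2].

### New results

**Theorem A.** *Let $X\subset\mathbb P^N$ have hyperplane class $H$, and fix a norm on $H^*(X)$. There is a constant $C$ such that, for all $d\ge1$, $n\ge0$ and $\alpha_i\in H^*(X)$,*
$$\sum_{H\cdot\beta=d}\big|\langle\alpha_1,\dots,\alpha_n\rangle_{0,n,\beta}\big|\le n!\,C^{n+d}\prod_i\|\alpha_i\| .$$
*In particular, the big quantum cohomology of every smooth projective variety converges near the large radius limit.*

**Theorem B** (stated precisely in §3). *For every projective bundle and every blowup along a smooth centre, the formal decomposition is analytic in the parameters and Borel summable in $z$. On the Gamma lattices, its sum is induced by Orlov's functors followed by explicit mutations. No semisimplicity is assumed.*

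**Theorem C.** *Let $Y$ be a projective bundle over $Z$, or let $Y=\operatorname{Bl}_ZX$.*

1. *If $Z$ (and $X$) satisfy (II), then so does $Y$.*
2. *$Y$ satisfies (II$_K$) if and only if $Z$ (and $X$) do.*

**Corollary D.**

1. *(II) holds for $\overline M_{0,n}$, complete flag varieties of types A and C, Bott–Samelson varieties and all rational surfaces.*
2. *(II$_K$) holds for every smooth projective toric variety.*
3. *For a Fano threefold, the following are equivalent: $b_3=0$; generic semisimplicity; existence of a full exceptional collection; (II).*

Theorem B uses the key idea of [MX]. One computes monodromy data by Mellin–Barnes integrals in the limit where only contracted curves survive, and then transports the answer isomonodromically, working in the Laplace-dual plane. Theorem A, proved by a separate positivity argument, makes this method unconditional.

## 2. Proof of Theorem A

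Notation in §§2.1–2.3 is local, and $C$ denotes constants independent of $n$ and $d$. Enlarging $N$, we assume $X\ne\mathbb P^N$.

Let $\mathcal P=\overline{\mathcal M}_{0,n}(\mathbb P^N,d)$, a smooth irreducible proper stack, with universal curve $\pi$ and universal map $f$. Put $H_i=\operatorname{ev}_i^*H$. For $l\ge1$ consider
$$A_l=\pi_*f^*\mathcal O(l),\qquad B_l=\pi_*(\omega_\pi\otimes f^*\mathcal O(l))=(R^1\pi_*f^*\mathcal O(-l))^\vee .$$
These are vector bundles of ranks $ld+1$ and $ld-1$. They commute with base change and with forgetting markings.

An *alteration* is a generically finite surjection $\widetilde{\mathcal P}\to\mathcal P$ from a smooth projective variety. Finitely many proper generically finite surjections to $\mathcal P$ are always dominated by one alteration.

### 2.1. Global generation

**Lemma 2.1.** *$B_l$ becomes globally generated on some alteration.*

*Proof.* For $\sigma\in H^0(\mathbb P^N,\mathcal O(l))$, let $\mathcal P_\sigma$ be the open locus where $f^*\sigma$ has exactly $ld$ zeros, all simple and away from nodes and markings. By Bertini's theorem these loci cover $\mathcal P$. Choose a finite subcover by nonempty ones.

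Ordering the zeros gives a finite étale cover of $\mathcal P_\sigma$. Take its closure in $\overline{\mathcal M}_{0,n+ld}(\mathbb P^N,d)$, and let $\widetilde{\mathcal P}$ be an alteration dominating these finitely many closures.

For each chosen $\sigma$ we obtain a family $(\pi',f')$ over $\widetilde{\mathcal P}$ with extra markings $y_1,\dots,y_{ld}$, along which $f'^*\sigma$ vanishes. Since the genus is zero, residues identify $\pi'_*\omega_{\pi'}(\sum y_j)$ with the trivial bundle of $ld$-tuples with sum zero. Multiplication by $f'^*\sigma$ gives a map
$$\mathcal O^{ld-1}\cong\pi'_*\omega_{\pi'}\Big(\sum y_j\Big)\longrightarrow\pi'_*(\omega_{\pi'}\otimes f'^*\mathcal O(l))=B_l .$$
This map is defined on all of $\widetilde{\mathcal P}$ and is an isomorphism over $\mathcal P_\sigma$. Together these maps generate $B_l$. ∎

### 2.2. Domination by an integral on $\mathcal P$

Write $X$ as the zero scheme of a section of $\mathcal O(k)^m$. Its normal bundle $\mathcal N$ is a subbundle of $\mathcal O_X(k)^m$. Embed the quotient as a subbundle of some $\mathcal O_X(k')^{m'}$ with $k'\geq 1$. This gives a fibrewise exact sequence
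$$0\to\mathcal N\to\mathcal O_X(k)^m\xrightarrow{\ \psi\ }\mathcal O_X(k')^{m'} .$$

Since $\Omega_{\mathbb P^N}(2)$ is globally generated, $T\mathbb P^N$ is a subbundle of some $\mathcal O(2)^a$. Thus $df$ is a section of $(\omega_\pi\otimes f^*\mathcal O(2))^a$ that vanishes identically on no non-contracted component.

Multiplication by $df$ embeds $A_l$ as a subbundle of $B_{l+2}^a$. Indeed, a section in the kernel on a fibre vanishes on all non-contracted components. It is constant on contracted components, so it vanishes by connectedness. Put
$$V=B_{k+2}^{am},\qquad V'=B_{k'+2}^{am'},\qquad U=(V/A_k^m)\oplus V' .$$

For a bundle $F$, write $h(F)=\sum h_j(F)=c(F^\vee)^{-1}$. If $F$ is globally generated, then $c_i(F)$ and $h_j(F)$ take effective cycle classes to effective cycle classes [Fu, Example 12.1.7].

**Lemma 2.2.** *The left side of Theorem A is at most $C^n\prod\|\alpha_i\|\cdot I_{n,d}$, where*
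$$I_{n,d}=\int_{\mathcal P}c(V)\,h(U)\,e^{\sum H_i}.$$

*Proof.* The stack $\mathcal M=\bigsqcup_{H\cdot\beta=d}\overline{\mathcal M}_{0,n}(X,\beta)$ is the zero scheme of a section of $A_k^m\subset V$. Since $\mathcal N$ is globally generated, $\mathcal N_d=\pi_*f^*\mathcal N$ is a bundle on $\mathcal M$. In K-theory it equals $T\mathcal P|_{\mathcal M}-T^{\rm vir}\mathcal M$. By Siebert's formula [Si], $[\mathcal M]^{\rm vir}$ is the part of expected dimension of $c(\mathcal N_d)\cap s(\mathcal M,\mathcal P)$.

On $\mathcal M$, the projection and $\psi$ define a map $V\to U$. On each fibre, its kernel consists of the sections $u\,df$ with $u\in H^0(f^*\mathcal O(k)^m)$ and $\psi u=0$. This kernel is $\mathcal N_d$. Hence $W=V|_{\mathcal M}/\mathcal N_d$ is a subbundle of $U|_{\mathcal M}$.

Choose an alteration $g$ on which $V$ and $V'$ are globally generated and $g^{-1}\mathcal M$ is a Cartier divisor $\Delta=\bigsqcup\Delta_\beta$. The defining section of $\mathcal M$ makes $\mathcal O(\Delta)$ a subbundle of $V$. Call the quotient $R$. Then $R$ and $U$ are globally generated, and so are $W$ and $U/W$ on $\Delta$.

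We have $g_*\big((1+\Delta)^{-1}\cap[\Delta]\big)=\deg g\cdot s(\mathcal M,\mathcal P)$, and
$$c(\mathcal N_d)(1+\Delta)^{-1}=c(R)\,c(W)^{-1}=\sum_{i,j}(-1)^jc_i(R)h_j(W).$$
Each class $c_i(R)h_j(W)\cap[\Delta_\beta]$ is effective.

Represent the $\alpha_i$ by harmonic forms for a Kähler metric in the class $H$. Wirtinger's theorem gives, for every effective cycle $S$ on $X^n$,
$$\Big|\int_S\alpha_1\boxtimes\dots\boxtimes\alpha_n\Big|\le\prod_i\sup|\alpha_i|\cdot\operatorname{vol}S\le C^n\prod_i\|\alpha_i\|\int_Se^{\sum H_i}.$$
Apply this to the evaluation images of the effective classes above, and sum over $i,j,\beta$. The left side of Theorem A is then at most
$$\frac{C^n\prod\|\alpha_i\|}{\deg g}\int_\Delta c(R)\,h(W)\,e^{\sum H_i}.$$

Since $h(U)=h(W)h(U/W)$, replacing $h(W)$ by $h(U)$ can only increase this integral. Finally,
$$\int_\Delta c(R)h(U)e^{\sum H_i}=\int_{\widetilde{\mathcal P}}\big(c(V)-c(R)\big)h(U)e^{\sum H_i}\le\deg g\cdot I_{n,d}.\qquad∎$$

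### 2.3. Localization

The following lemma completes the proof of Theorem A. Estimates of this kind go back to [I1] and [Z].

**Lemma 2.3.** $I_{n,d}\le n!\,C^{n+d}$.

*Proof.* Use $h(U)=h(V)h(V')h(A_k)^{-m}$ and the natural torus linearizations of $A_l$ and $B_l$. Take weights $\lambda_i=t\lambda_i^0$, where the $\lambda_i^0\in\mathbb C$ are small, distinct, and no three lie on a real line.

By the normalization sequence, on each fixed component $A_l$ and $B_l$ are rationally signed sums of $O(d)$ characters. Their weights lie in the convex hull of the $l\lambda_i$. For the three values of $l$ that occur, we may assume these weights have modulus at most $1/2$ when $|t|\le1$. The integrand then restricts to a scalar that is holomorphic in $|t|\le1$ and bounded by $C^{n+d}$.

The equivariant integral is a power series in $t$ with constant term $I_{n,d}$. By localization and the maximum principle, it suffices to bound $\sum_\Gamma|J_\Gamma|$ for $|t|=1$. Here $J_\Gamma$ is the integral of the inverse normal Euler class over the fixed component with decorated tree $\Gamma$.

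Kontsevich's formula ([Ko], [CK, §9.2]) gives $J_\Gamma=|\operatorname{Aut}\Gamma|^{-1}\prod_eJ_e\prod_vJ_v$, where
$$J_e=\frac{(-1)^{d_e}d_e^{2d_e-1}}{(d_e!)^2(\lambda_i-\lambda_j)^{2d_e}}\prod_{l\ne i,j}\prod_{b=0}^{d_e}\Big(\frac{b\lambda_i+(d_e-b)\lambda_j}{d_e}-\lambda_l\Big)^{-1},$$
$$J_v=\prod_{l\ne i}(\lambda_i-\lambda_l)^{m_v-1}\Big(\sum_{e\ni v}w_{v,e}\Big)^{m_v+n_v-3}\prod_{e\ni v}w_{v,e}.$$
The edge $e$ has degree $d_e$ and end labels $i,j$. The vertex $v$ has label $i$, valence $m_v$ and $n_v$ markings, and $w_{v,e}=d_e/(\lambda_i-\lambda_j)$.

Non-collinearity gives $|J_e|\le C^{d_e}$. It also bounds $|\sum_{e\ni v}w_{v,e}|$ from below when $m_v\le2$, which covers all negative exponents. With $d_v=\sum_{e\ni v}d_e$, and using $d_v^b\le b!\,e^{d_v}$, we get
$$|J_v|\le C^{d_v+n_v}d_v^{m_v+n_v}\le (e^2C)^{d_v+n_v}\,m_v!\,n_v! .$$
Since $\sum d_v=2d$, it remains to bound $\sum_\Gamma|\operatorname{Aut}\Gamma|^{-1}\prod m_v!\,n_v!$.

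Number the $p\le d+1$ vertices, which replaces $|\operatorname{Aut}\Gamma|^{-1}$ by $1/p!$. There are $(p-2)!/\prod(m_v-1)!$ trees with given valences, and $n!/\prod n_v!$ distributions of the markings. Also $\prod m_v\le4^d$. The number of choices of $p$, $(m_v)$, $(n_v)$, degrees and labels is at most $C^{n+d}$. The bound follows. ∎

### 2.4. The convergence domain

Set the Novikov variables to $1$. Write $\star_\tau$ as a series in $e^{\tau_2\cdot\beta}$ and the coordinates of $\tau_{\ge4}$. Let $\mathcal U_X\subset H^{\rm ev}(X)$ be the largest open set where it converges absolutely and locally uniformly.

By the dimension axiom, a term of class $\beta\neq0$ has degree $O(H\cdot\beta)$ in $\tau_{\ge4}$. Theorem A therefore gives $S-tH\subset\mathcal U_X$ for every compact $S$ and all $t\gg0$. As $\mathcal U_X$ is stable under $\tau\mapsto\tau-tH$ for $t\geq 0$, it is connected. As usual, $M_X$ converges there for $z\ne0$, because it solves a linear equation with a regular singularity at the large radius limit.

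## 3. Precise statement of Theorem B

Let $\pi:D=\mathbb P(V)\to Z$ be the bundle of lines in a vector bundle of rank $r\ge2$. Let $\delta_1,\dots,\delta_r$ be the Chern roots of $V$, and put $\rho=c_1(V)$. We treat two cases together.

- **(P)** $Y=D$, $j=\mathrm{id}$, $p=c_1(\mathcal O(1))$ and $\epsilon=0$. The *base* is $Z$. After twisting, we assume $V^\vee$ is globally generated.
- **(B)** $\varphi:Y\to X$ is the blowup of $\iota:Z\hookrightarrow X$, with normal bundle $V$ and exceptional divisor $j:D\hookrightarrow Y$. Here $p=-[D]$ and $\epsilon=1$. The *base* is $X$.

Put $c=r-\epsilon$. Then $c_1(Y)=cp+\eta$, where $\eta$ comes from the base and $\eta|_Z=c_1(Z)+\rho$. Fix an ample integral class $\omega$ on the base. We often omit pullbacks.

### The functors

For $k\in\mathbb Z$ put
$$\vartheta_k=-\pi(2k+\epsilon)/c,\qquad u_k=ce^{\mathrm i\vartheta_k},\qquad O_k(E)=j_*(\pi^*E\otimes\mathcal O(k)).$$
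Fix a small $\phi>0$, and put $\theta=\phi-\pi/2$ and $I=\{k:|\vartheta_k-\phi|<\pi\}$. The set $I$ consists of $c$ consecutive integers and contains $0$ or $-1$.

The *pieces* $X_\nu$ are one copy of $Z$ for each $k\in I$ and, in case (B), the variety $X$. For the last piece put $u_X=0$ and $O_X=L\varphi^*$. By Orlov's theorem [O] and Serre duality, the images of
$$\dots,\ O_{-2},\ O_{-1},\ O_X,\ O_0,\ O_1,\ \dots\qquad(k\in I)\tag{1}$$
form a semiorthogonal decomposition of $D^b(Y)$. In case (P), omit $O_X$.

The numbers $\operatorname{Re}(e^{-\mathrm i\phi}u_\nu)=\operatorname{Im}(e^{-\mathrm i\theta}u_\nu)$ are distinct. Write $\nu'\prec\nu$ if this number is larger for $\nu'$.

Let $F_\nu$ be $O_\nu$ followed by right mutation through those components $\nu'\prec\nu$ that stand to its right in (1). If $\nu\in I$, also shift by $[\epsilon]$. The $F_\nu$ are Fourier–Mukai embeddings, and their images, in the order $\prec$, form a semiorthogonal decomposition. In particular $K(Y)=\bigoplus F_\nu K(X_\nu)$. With $W_\nu=\sum_{\nu'\prec\nu}O_{\nu'}K(X_{\nu'})_{\mathbb C}$, we have
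$$F_kE\in(-1)^\epsilon O_kE+W_k,\qquad F_XE\in O_XE+W_X,\qquad [F_\nu E,W_\nu)=0.\tag{2}$$

### The formal decomposition

Specialize all Novikov variables by $Q^\beta\mapsto x^{\omega\cdot\beta}$, and let $t\in H^{\rm ev}(Y)$. A superscript $\circ$ denotes the value at $x=t=0$.

**Theorem 3.1** ([IK, Theorem 5.1], [I4, Theorem 5.18]; see also [I5, §2]). *There are $\sigma_\nu\in H^{\rm ev}(X_\nu)[[x,t]]$ and an invertible*
$$\Psi\in\operatorname{Hom}\Big(H^*(Y),\bigoplus H^*(X_\nu)\Big)[[x,t,z]]$$
*with the following properties.*

1. *$\partial\sigma/\partial t$ is invertible. The map $\Psi$ intertwines the quantum connection of $Y$, in the directions $x,t,z$, with the pullback by $\sigma$ of those of the pieces. It preserves the pairing $(a(-z),b(z))$.*
2. *$\sigma_k^\circ\in u_k-\mathrm i\vartheta_k\rho+H^{\ge4}(Z)$ and $\sigma_X^\circ\in H^{\ge4}(X)$.*
3. *Put $P=\Psi^\circ$, $\widetilde P=z^\mu Pz^{-\mu}$ and $w=e^{\mathrm i\vartheta_k}/z$. For $a\in H^*(Z)$ and $0\le l<c$,*
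$$\widetilde P_k\,j_*(p^la)=\mathrm i^\epsilon c^{-1/2}w^{l-(c-1)/2}\,(a+O(z)).$$
*In case (B), also $\widetilde P_k\varphi^*=O(z^{r/2})$ and $\widetilde P_X=\varphi_*+O(z)$.*

The sources keep a variable $q$ for the class of a line in a fibre. Their series are homogeneous, so we may put $q=1$. Then $\widetilde P$ is their initial value with $(q,z)$ replaced by $(z^{-c},1)$. Their index is $-k$ in case (P) and $k$ in case (B).

Replacing $k$ by $k+c$ adds $2\pi\mathrm i\rho$ to $\sigma_k$, which leaves the connection unchanged, and multiplies $\Psi_k$ by $(-1)^{c-1}$. So we may use the index set $I$.

We also use the classical summability theorem [PS, Chapter 7].

**Theorem 3.2.** *Suppose a meromorphic linear differential equation at $z=0$ is formally a direct sum of regular singular equations with solutions multiplied by factors $e^{-v/z}$. Let $g=\sum g_kz^k$ be a formal solution, and let $\theta'$ differ from the arguments of all nonzero $v$. Then $b=\sum g_k\zeta^k/k!$ converges near $0$ and extends with exponential growth to a sector around $\arg\zeta=\theta'$. The Borel sum*
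$$g^{\theta'}=\mathcal Lb=z^{-1}\int_0^{e^{\mathrm i\theta'}\infty}e^{-\zeta/z}b(\zeta)\,d\zeta$$
*extends to a solution asymptotic to $g$ on $|\arg z-\theta'|<\pi/2+\varepsilon$. The sums along an interval of such directions continue each other analytically.*

At $x=t=0$ the flat sections of the piece $X_\nu$ are
$$s_E^\circ=e^{-\sigma_\nu^\circ/z}z^{-\mu}z^{c_1(X_\nu)}\gamma(E).\tag{3}$$
A nonzero one has size $|e^{-u_\nu/z}|$ up to powers of $|z|$. So Theorem 3.2 applies to $P^{\pm1}$, with $v$ running over the differences of the $u_\nu$, and the direction $\theta$ is allowed.

**Theorem B.** *The map $\sigma$ converges near $(x,t)=0$. There, $\Psi$ has a Borel sum $\Psi^\theta$ that is holomorphic in $(x,t)$. For small $(x,t)$ with $x\ne0$, the points $\tau=t+\omega\log x$ and $\tau_\nu=\sigma_\nu+\omega\log x$ lie in $\mathcal U_Y$ and $\mathcal U_{X_\nu}$, and*
$$\Psi^\theta\,s_{F_\nu E}(\tau,z)=s_E(\tau_\nu,z)\qquad\text{for all }E\in K(X_\nu).$$

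The claim about the domains follows from Theorem A. For the pieces, $\omega$ is ample and §2.4 applies. For $Y$, take $H$ to be a very ample multiple of $c_1(Y)+m\omega$ with $m\gg0$. A nonzero term with $n$ insertions then has $H\cdot\beta=O(1+n+\omega\cdot\beta)$, so the series converges for small $(x,t)$.

## 4. Transport from the boundary

Use the formal coordinates $\mathbf s=(x,t')$, where $t'=\sigma-\sigma^\circ$. Put
$$A=\bigoplus_\nu e^{-\sigma_\nu^\circ/z}M_{X_\nu}(x,\sigma_\nu^\circ+t'_\nu),\qquad B=(M_Y^\circ)^{-1}M_Y(x,t).$$
The divisor equation gives $zx\partial_xM=M(\omega\star)-\omega M$. At $x=0$ we have $\omega\star=\omega$, so $M^\circ$ commutes with $\omega$. Hence $A$ satisfies
$$z\partial_\alpha A=A(\alpha\star),\qquad zx\partial_xA=A(\omega\star)-\omega A,\qquad A^\circ=1,\tag{4}$$
and $B$ satisfies the same equations in $(x,t)$.

Since $\omega$ is nilpotent, these equations show that the Taylor coefficients of $A^{\pm1}$ and $B^{\pm1}$ are polynomials in $z^{-1}$. They also give $B=1+O(z^{-1})$ and $B\,1=1+t/z+O(z^{-2})$.

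By Theorem 3.1, $\Theta=A\Psi B^{-1}$ satisfies $\partial_t\Theta=0$ and $zx\partial_x\Theta=\Theta\omega-\omega\Theta$. Nilpotence forces $\Theta$ to be constant. Thus
$$A\Psi=PB,\qquad P\omega=\omega P.\tag{5}$$

Define Banach spaces of matrix series by
$$\mathcal E_a=\Big\{\sum_{k\ge0}f_kz^{-k}:\sup_k\frac{k!\,\|f_k\|}{a^k}<\infty\Big\},\qquad \mathcal G_R=\Big\{\sum_{k\ge0}g_kz^k:\sup_k\frac{R^k\|g_k\|}{k!}<\infty\Big\}.$$

**Lemma 4.1.** *For every $a>0$, the maps $\mathbf s\mapsto A^{\pm1}\in\mathcal E_a$ are holomorphic near $0$.*

*Proof.* By Theorem A, the products of the pieces are holomorphic and bounded on a polydisc in $\mathbf s$. For $\mathbf s_0$ in it, write $A(\xi\mathbf s_0)=\sum A_k\xi^k$ and $u=1/z$. By (4),
$$(k+u\operatorname{ad}\omega)A_k=u\sum_{l<k}A_lC_{k-l},$$
where the $\|C_l\|$ are uniformly bounded.

Choose $m$ with $(\operatorname{ad}\omega)^m=0$, and put $S_k=\sum_{l\le k}\|A_l\|$. Inverting the left side gives $S_k\le(1+C|u|/k)^mS_{k-1}$. Hence $\|A_k\|\le b_k^m$, where $b_k=\prod_{l=1}^k(1+C|u|/l)$. Since $\sum b_ky^k=(1-y)^{-1-C|u|}$, we obtain
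$$\|A(\xi\mathbf s_0)\|\le(1-|\xi|^{1/m})^{-m(1+C|u|)}\le2e^{a|u|/3}$$
for small $\xi$.

Cauchy's inequality in $u$ now bounds $A$ in $\mathcal E_a$. A bounded map with holomorphic coefficients is holomorphic. The same argument applies to $A^{-1}$. ∎

**Proposition 4.2.** *The map $\sigma$ converges, $\Psi$ is Borel summable in the direction $\theta$ uniformly near $\mathbf s=0$, and $\Psi^\theta=A^{-1}P^\theta B$.*

*Proof.* Let $\pi_+$ and $\pi_-$ project onto the nonnegative and the negative powers of $z$. For $a<R$,
$$\sum_k\frac{a^k}{k!}\frac{(m+k)!}{R^{m+k}}=\frac{R}{R-a}\,\frac{m!}{(R-a)^m},\qquad \sum_k\frac{a^{m+k}}{(m+k)!}\frac{k!}{R^k}\le\frac R{R-a}\,\frac{a^m}{m!}.$$
So multiplication in either order, followed by projection, gives bounded bilinear maps
$$\pi_+:\mathcal E_a\times\mathcal G_R\to\mathcal G_{R-a},\qquad \pi_-:\mathcal E_a\times\mathcal G_R\to\mathcal E_a .$$

Take any $a$ so small that $P^{\pm1}\in\mathcal G_{4a}$. Equation (5) implies, as formal series in $\mathbf s$,
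$$\Psi=\pi_+\big(A^{-1}\pi_+(PB)\big),\qquad B=1+\pi_-\big(P^{-1}\pi_-((A-1)\Psi)\big).$$
Substituting the first identity into the second gives $B=1+\mathcal K_{\mathbf s}B$. The operator $\mathcal K_{\mathbf s}$ is a composite
$$\mathcal E_a\to\mathcal G_{3a}\to\mathcal G_{2a}\to\mathcal E_a\to\mathcal E_a .$$
It is holomorphic in $\mathbf s$, and $\mathcal K_0=0$.

The unique formal solution $B$ is therefore the Taylor series of $(1-\mathcal K_{\mathbf s})^{-1}1$. So $B$ is holomorphic in $\mathbf s$ with values in $\mathcal E_a$. The $z^{-1}$ coefficient of $B\,1$ shows that $t(x,t')$ converges. By the inverse function theorem, so does $\sigma$.

Let $b$ be the Borel transform of $P$. It is holomorphic with exponential growth on the union $\Omega$ of a disc and a sector around $\theta$. Halve the radius and the angle to obtain $\Omega'$. Decrease $a$ so that closed discs of radius $3a$ centred in $\Omega'$ lie in $\Omega$. Then $\|b^{(k)}\|\le Ck!(3a)^{-k}e^{C|\zeta|}$ on $\Omega'$.

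Write $A^{-1}=\sum\bar A_kz^{-k}$ and $B=\sum B_lz^{-l}$. The series
$$b_{\mathbf s}=\sum_{k,l}\bar A_k\,b^{(k+l)}B_l$$
is dominated by $C'e^{C|\zeta|}\sum_m(2/3)^m$. So it is holomorphic in $(\mathbf s,\zeta)$, with exponential growth on $\Omega'$. Comparing Taylor coefficients in $\mathbf s$ shows that it is the Borel transform of $\Psi$.

Integration by parts gives $\mathcal Lb^{(k)}=z^{-k}P^\theta-\pi_-(z^{-k}P)$. Hence the Taylor coefficients of $A^{-1}P^\theta B-\mathcal Lb_{\mathbf s}$ are those of $\pi_-\Psi=0$. ∎

For $E\in K(Y)$ put $s_E^\circ=(M_Y^\circ)^{-1}z^{-\mu}z^{c_1(Y)}\gamma(E)$. By the divisor equation, $s_E(\tau)=B^{-1}x^{-\omega/z}s_E^\circ$ on $Y$, and $s_E(\tau_\nu)=A^{-1}x^{-\omega/z}s_E^\circ$ on the pieces. Since $P^\theta$ commutes with $\omega$, Proposition 4.2 reduces Theorem B to the identity
$$P^\theta s^\circ_{F_\nu E}=s_E^\circ.\tag{6}$$

## 5. The boundary computation

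Integrals of the type used here also appear in [MX] and [SS]. We need their exact normalization relative to $P$.

At $x=t=0$, the only curve classes are multiples $d\ell$ of a line in a fibre of $\pi$. The two-pointed moduli space has virtual dimension $\dim Y-1+dc$. It evaluates into $D\times_ZD$, which has dimension $\dim Y-1+c$. So only $d=1$ contributes to $c_1(Y)\star$. In that degree the space is smooth of the expected dimension and birational to $D\times_ZD$. Therefore
$$\mathsf E\star=\eta+c(p+T),\qquad T=j_*\pi^*\pi_*j^* .$$

Put $q=z^{-c}$ and $f_E=z^{-\eta}z^\mu s_E^\circ$. Flatness on $Y$ becomes
$$(q\partial_q+p+qT)f=0.\tag{7}$$
By homogeneity of $M_Y^\circ$, the function $f_E$ is the unique solution with $f=q^{-p}\gamma(E)+O(|q|^{1/2})$ as $q\to0$ along a ray.

Put $R(\lambda)=\prod(\lambda+\delta_i)$. Since $R(p)=0$ on $D$, the quotient $L(\lambda)=R(\lambda)/(\lambda-p)$ lies in $H^*(D)[\lambda]$. We have $\pi_*L=1$, $\pi_*(pL)=\lambda$ and $j^*j_*=(-p)^\epsilon$. Hence, for $a\in H^*(Z)$,
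$$(p-\lambda)j_*(La)=-j_*(Ra),\qquad Tj_*(La)=(-\lambda)^\epsilon j_*a.\tag{8}$$
Gamma functions below are expanded in the nilpotent classes $\delta_i$ and $p$.

### The copies of $Z$

The block $P^{-1}|_{H^*(X_k)}$ satisfies Theorem 3.2 with $v=u_\nu-u_k$. For $\nu\ne k$ we have $\operatorname{Re}(e^{-\mathrm i\vartheta_k}v)<0$. So its sums in the directions $|\theta'-\vartheta_k|\le\pi/2$ glue to a solution $S_k$, asymptotic to the block on $|\arg z-\vartheta_k|\le\pi$.

**Lemma 5.1.** $s^\circ_{O_kE}=(-1)^\epsilon S_k\,s_E^\circ$.

*Proof.* Work on the ray $\arg z=\vartheta_k$, where $w>0$ and $w^c=(-1)^\epsilon q$. Put
$$G(\lambda)=\frac{\prod\Gamma(\lambda+\delta_i)}{\Gamma(1+\lambda)^\epsilon},\qquad a=\mathrm i^\epsilon(2\pi)^{(1-c)/2}\gamma(E),$$
$$f=\frac1{2\pi\mathrm i}\int_{\operatorname{Re}\lambda=1/2}w^{-c\lambda}\,j_*\big(L(\lambda)G(\lambda)a\big)\,d\lambda .$$
The integrand decays exponentially. The function $(\lambda+1)^\epsilon G(\lambda+1)=R(\lambda)G(\lambda)$ is holomorphic for $\operatorname{Re}\lambda>-1$. So (8) and a shift of contour show that $f$ solves (7).

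Move the contour to $\operatorname{Re}\lambda=-1/2$. As $q\to0$ we get
$$f=q^{-p}j_*\Big(e^{\pi\mathrm i(2k+\epsilon)p}\,\frac{\prod\Gamma(1+p+\delta_i)}{\Gamma(1+p)^\epsilon}\,a\Big)+O(|q|^{1/2}).$$
The main term is $q^{-p}\gamma(O_kE)$. This follows from Riemann–Roch for $j$ and the identities
$$j^*\widehat\Gamma_Y=\widehat\Gamma_Z\,\Gamma(1-p)^\epsilon\prod\Gamma(1+p+\delta_i),\qquad \frac{e^{2\pi\mathrm ip}-1}{2\pi\mathrm ip}=\frac{e^{\pi\mathrm ip}}{\Gamma(1+p)\Gamma(1-p)} .$$
Hence $f=f_{O_kE}$.

For $w\to\infty$, move the contour to $\lambda=w(1+\mathrm iy)$. In Stirling's formula the real part of the exponent is $cw\big(\tfrac12\log(1+y^2)-y\arctan y-1\big)$, which decreases strictly with $|y|$. Laplace's method gives
$$\frac1{2\pi\mathrm i}\int w^{-c\lambda}\lambda^mG\,d\lambda=(2\pi)^{(c-1)/2}c^{-1/2}e^{-cw}w^{m+\rho-(r+\epsilon-1)/2}\big(1+O(w^{-1/2})\big).$$

In case (B) we have the key formula $j_*(L(0)a)=\varphi^*\iota_*a$ [Fu, §6.7]. So in both cases
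$$j_*(La)=\sum_{l<c}j_*\big(p^l(\lambda^{r-1-l}+\text{lower powers of }\lambda)\,a\big)+\epsilon\,\varphi^*\iota_*a,$$
where the lower terms have coefficients in $H^*(Z)$.

Let $\widehat P$ be a Borel sum of $P$ in an allowed direction close to $\vartheta_k$, and apply Theorem 3.1(3). The $c$ summands contribute equally, and the last term is negligible. We obtain
$$z^{-\eta}z^\mu\widehat P_k\,s^\circ_{O_kE}=(-1)^\epsilon e^{-cw}w^\rho\big(\gamma(E)+o(1)\big).$$
The errors above save a power of $w$, so they absorb the logarithms coming from $z^{\eta}$ and $w^{\rho}$.

By (3) and Theorem 3.1(2), $z^{-\eta}z^\mu s^\circ_{E'}=e^{-cw}w^\rho(\gamma(E')+o(1))$ for every $E'\in K(X_k)_{\mathbb C}$. Thus the $k$-component of the flat section $\widehat Ps^\circ_{O_kE}$ is $(-1)^\epsilon s_E^\circ$. The other components vanish, because $e^{-u_k/z}$ is exponentially smaller than every other $e^{-u_\nu/z}$ on this ray. For the same reasons, $\widehat PS_ks_E^\circ=s_E^\circ$. ∎

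### The piece $X$

**Lemma 5.2.** *In case (B), $s^\circ_{O_XE}$ grows at most like a power of $1/|z|$ on $\arg z=\phi$, and $P_X^\theta s^\circ_{O_XE}=s_E^\circ$.*

*Proof.* Put $\alpha=\gamma(E)$, $G(\lambda)=\Gamma(-\lambda)\prod\Gamma(\lambda+\delta_i)/\Gamma(1+\delta_i)$, and
$$f=\varphi^*\alpha+\frac1{2\pi\mathrm i}\int_{\operatorname{Re}\lambda=1/2}q^{-\lambda}j_*(LG\,\iota^*\alpha)\,d\lambda .$$
The integral converges for $|\arg q|<(r+1)\pi/2$.

We have $(-\lambda-1)G(\lambda+1)=RG$. The only pole of $RG$ in $|\operatorname{Re}\lambda|\le1/2$ is a simple pole at $0$, with residue $-1$. By (8), the operator in (7) sends the integral term to $j_*\iota^*\alpha$. It sends $\varphi^*\alpha$ to $-j_*\iota^*\alpha$. So $f$ solves (7).

For $h\in\lambda H^{\rm ev}(Z)[[\lambda]]$ put $J(h)=-j_*\big((h/\lambda)|_{\lambda=p}\big)$. The map $J$ is graded, additive and multiplicative, and $J(\lambda)=p$. Moving the contour to $\operatorname{Re}\lambda=-1/2$ gives
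$$f=(1+J(g-1))\,\varphi^*\alpha+O(|q|^{1/2}),\qquad g=q^{-\lambda}\,\Gamma(1-\lambda)\prod\frac{\Gamma(1+\lambda+\delta_i)}{\Gamma(1+\delta_i)} .$$

Riemann–Roch for the sequence $0\to TY\to\varphi^*TX\to j_*(V/\mathcal O(-1))\to0$ [Fu, Lemma 15.4] gives
$$\operatorname{ch}TY-\varphi^*\operatorname{ch}TX=J\Big(e^{-\lambda}-1+\sum(e^{\lambda+\delta_i}-e^{\delta_i})\Big).$$
Since $\log\widehat\Gamma$ is linear in the components of the Chern character,
$$1+J(g-1)=\exp J(\log g)=q^{-p}\,\widehat\Gamma_Y/\varphi^*\widehat\Gamma_X .$$
Thus $f=f_{O_XE}$.

As $q\to\infty$, the original integral gives $f=\varphi^*\gamma(E)+O(|q|^{-1/2})$. Both claims now follow from $\widetilde P_X=\varphi_*+O(z)$ and (3). ∎

### Proof of (6)

Define $\Phi_\nu:K(X_\nu)_{\mathbb C}\to K(Y)_{\mathbb C}$ by $P^\theta s^\circ_{\Phi_\nu E}=s_E^\circ$. We must show $\Phi_\nu=F_\nu$.

For $k\in I$, both $P^\theta$ and $S_k$ have their asymptotic expansions on $\arg z=\phi$. By Lemma 5.1, the flat section $P^\theta s^\circ_{O_kE}-(-1)^\epsilon s_E^\circ$ is $O(z^me^{-u_k/z})$ there, for every $m$. So only its components $\nu\prec k$ can be nonzero. Lemma 5.2 gives the corresponding statement for the piece $X$.

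By induction along $\prec$, we get $W_\nu=\bigoplus_{\nu'\prec\nu}\operatorname{im}\Phi_{\nu'}$. Then (2) gives $\Phi_\nu E-F_\nu E\in W_\nu$.

The expansion of $P^\theta$ also holds on $\arg z=\phi-\pi$. So for $\nu'\prec\nu$, the constant $[\Phi_\nu E,\Phi_{\nu'}E')$ is bounded on $\arg z=\phi$ by a power of $|z|$ times $|e^{(u_\nu-u_{\nu'})/z}|$. This bound tends to $0$, so the constant vanishes.

The pairing is therefore block triangular, and hence nondegenerate on $W_\nu$. Both $\Phi_\nu E$ and $F_\nu E$ are left orthogonal to $W_\nu$, and their difference lies in $W_\nu$. So they are equal. This proves (6) and Theorem B. ∎

## 6. Gamma conjecture II

**Proof of Theorem C.** Fix a small $x\ne0$. The map $\tau\mapsto(\tau_\nu)$ is a local biholomorphism. The operator $\Psi|_{z=0}$ is an isometry that conjugates $\mathsf E\star$ on $Y$ to the direct sum of these operators on the pieces.

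The eigenvalues on $X_\nu$ lie near $u_\nu$, and the $u_\nu$ are distinct. So the spectrum is generically simple for $Y$ exactly when it is so for every piece. In that case the eigenvalues are local coordinates, and we may choose $t$ so that the numbers $\operatorname{Im}(e^{-\mathrm i\theta}v_a)$ are distinct.

The map $(\Psi^\theta)^{-1}$ tends to $(\Psi|_{z=0})^{-1}$ on a sector of opening greater than $\pi$. It therefore sends the asymptotic bases of the pieces, concatenated in the order $\prec$, to the asymptotic basis of $Y$. By Theorem B, it acts on K-classes by $\bigoplus F_\nu$.

This map is an isomorphism of lattices, which proves (2). The $F_\nu$ send full exceptional collections on the pieces to a full exceptional collection on $Y$ in the required order, which proves (1). ∎

**Proof of Corollary D.**

(1) Let $\mathcal C$ be the smallest class that contains the point and is closed under projective bundles and under blowups with centres in $\mathcal C$. Its members satisfy (II) by Theorem C. By induction on the construction, $\mathcal C$ is closed under products.

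The flag varieties in question and the Bott–Samelson varieties are towers of projective bundles. Rational surfaces are iterated point blowups of $\mathbb P^2$ or of Hirzebruch surfaces. By Keel [Ke], $\overline M_{0,n+1}$ is an iterated blowup of $\overline M_{0,n}\times\mathbb P^1$ along centres $\overline M_{0,a}\times\overline M_{0,b}$ with $a,b<n$. So all these varieties lie in $\mathcal C$.

(2) Equivariant weak factorization [AKMW] joins any smooth projective toric variety to projective space by blowups and blowdowns of smooth projective toric varieties along smooth invariant centres. The components of the centres are toric of smaller dimension. Apply Theorem C(2) and induction on dimension.

(3) Semisimplicity and the existence of a full exceptional collection each force $b_3=0$. It remains to prove (II) when $b_3=0$.

By the classification [MM, IP], such a threefold is one of the following:

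- the blowup of a Fano threefold along a smooth curve;
- a projective bundle over $\mathbb P^2$ or $\mathbb P^1\times\mathbb P^1$;
- $\mathbb P^3$, the quadric $Q$, $V_5$, or a threefold $V_{22}$.

In the first case the curve is rational and the blown-down threefold has $b_3=0$. By Theorem C, [HK] and induction on the Picard number, only $V_5$ and $V_{22}$ remain. We first prove (II$_K$) for them.

The blowup of $V_5$ in a line is the blowup of $Q$ in a twisted cubic [IP]. So Theorem C(2) applies to $V_5$.

Property (II$_K$) is deformation invariant, so we may take $V_{22}$ general. All its lines then have normal bundle $\mathcal O\oplus\mathcal O(-1)$. Blow up a line $\ell$ and flop the strict transforms of the lines meeting $\ell$. The result is the blowup of $V_5$ in a smooth rational quintic [IP, §§4.2–4.3].

The flopping curves are disjoint. Indeed, $V_{22}$ is cut out by quadrics and contains no plane, so it has no three coplanar lines. Their normal bundles are colength-one subsheaves of $\mathcal O\oplus\mathcal O(-1)$, hence of type $(-1,-1)$ or $(0,-2)$. By Reid's pagoda construction [R, §5], the two sides of the flop become isomorphic after successive blowups of smooth rational curves. Theorem C(2) now gives (II$_K$) for $V_{22}$.

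For $V_5$ and every $V_{22}$, the asymptotic basis is thus a semiorthonormal basis of the K-lattice. These threefolds have full exceptional collections, by Orlov and Kuznetsov. Nogin proved that mutations and sign changes act transitively on their semiorthonormal bases ([N]; see also [Po]). Hence the asymptotic basis consists of the classes of a full exceptional collection. ∎
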